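\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Vol}{\operatorname{Vol}_{\Omega_0}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Sharp systolic inequalities for odd-symplectic forms]{On the sharp range of the local systolic inequality for odd-symplectic forms}
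\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The local systolic inequality compares the volume of an odd-symplectic form near a Zoll one with the actions of its short closed characteristics. It is known for $C^2$-small perturbations. We prove it for perturbations that are only $C^0$-small and $C^1$-bounded, under a one-sided bound $K<\pi$ on the twist of the characteristic flow, and we show that it fails for every $K>\pi$. The reference form may be Zoll or Besse, in any dimension and any cohomology class. In particular, the conjecture of Benedetti and Kang holds in the $C^1$-topology and in no weaker H\"older topology. As an application, Viterbo's inequality holds near the unit ball for convex bodies whose principal curvatures lie in a given compact subset of $(\frac12,\infty)$. The constant $\frac12$ is optimal, so the ball is not a local maximizer of the systolic ratio among convex bodies in the Hausdorff topology.
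\end{abstract}

\maketitle

\section{Introduction}

\subsection{Odd-symplectic forms}
Let $\Sigma$ be a closed connected manifold of dimension $2n-1$ with $n\geq2$, and put $m=n-1$. A smooth closed $2$-form on $\Sigma$ is \emph{odd-symplectic} if its kernel is a line field. The integral curves of this line field are its \emph{characteristics}. Such forms describe Hamiltonian dynamics on regular energy levels.

\begin{definition}
An odd-symplectic form $\Omega_0$ is \textbf{Besse} if its kernel is spanned by the generator $R_0$ of an effective action $\theta_t$ of $S^1=\R/\Z$. It is \textbf{Zoll} if the action can be chosen free.
\end{definition}

We fix a Besse form $\Omega_0$, such an action, and an invariant $1$-form $\alpha_0$ with $\alpha_0(R_0)=1$. We orient $\Sigma$ by $\alpha_0\wedge\Omega_0^m$. We also fix an invariant $\Omega_0$-compatible complex structure $J_0$ on $\ker\alpha_0$, and let $\nabla$ be the Levi-Civita connection of $g=\alpha_0^2+\Omega_0(\cdot,J_0\cdot)$. A closed form $\Omega$ that is $C^0$-close to $\Omega_0$ is odd-symplectic, and it determines a vector field $R$ by $\iota_R\Omega=0$ and $\alpha_0(R)=1$. The flow of $R$ is denoted by $\varphi_t$.

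\begin{definition}
The \textbf{twist} of $\Omega$ is the function
\[
\tau_\Omega(w)=\Omega_0\big(\nabla_w(R-R_0),w\big),\qquad w\in\ker\alpha_0,\quad |w|_g=1 .
\]
\end{definition}

The twist measures the angular speed, relative to the circle action, at which nearby characteristics turn around each other. For the suspension of a Hamiltonian flow on a flat torus it is the Hessian of the Hamiltonian.

\subsection{Local systolic inequalities for odd-symplectic forms}
Write $C_0=[\Omega_0]$, and let $\Xi^2_{C_0}(\Sigma)$ be the space of closed $2$-forms in this class. The action $\A_\Omega$, the volume $\Vol$ and the Zoll polynomial $P$ are recalled in Section \ref{sec:prelim}. The infimum and supremum of $\A_\Omega$ are taken over short closed characteristics. Our main theorem is proved in Section \ref{sec:main}.

\begin{theorem}\label{thm:main}
Let $\Omega_0$ be Besse. For every $K<\pi$ and every $L>0$ there are $\delta,c>0$ such that the following holds for all $\Omega\in\Xi^2_{C_0}(\Sigma)$ with
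\begin{equation}\label{eq:hyp}
\|\Omega-\Omega_0\|_{C^0}\leq\delta,\qquad \|\Omega-\Omega_0\|_{C^1}\leq L .
\end{equation}
\begin{enumerate}
\item[(i)] If $\tau_\Omega\leq K$, then $\Omega$ has a short closed characteristic and
\[
\Vol(\Omega)-P(\inf\A_\Omega)\geq c\,(\sup\A_\Omega-\inf\A_\Omega)^n .
\]
\item[(ii)] If $\tau_\Omega\geq -K$, then $\Omega$ has a short closed characteristic and
\[
P(\sup\A_\Omega)-\Vol(\Omega)\geq c\,(\sup\A_\Omega-\inf\A_\Omega)^n .
\]
\end{enumerate}
In either case the left-hand side vanishes if and only if every point lies on a short closed characteristic. When $\Omega_0$ is Zoll, this happens if and only if $\Omega$ is Zoll.
\end{theorem}

The constant $\pi$ is optimal for every $\Omega_0$. The examples are constructed in Section \ref{sec:examples}.

\begin{theorem}\label{thm:sharp}
Let $\Omega_0$ be Besse and let $K>\pi$. There is a $C^1$-bounded family $\Omega^\mu\in\Xi^2_{C_0}(\Sigma)$, converging to $\Omega_0$ in $C^0$ as $\mu\to0$, such that
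\[
\tau_{\Omega^\mu}\leq K\qquad\text{and}\qquad \Vol(\Omega^\mu)<P(\inf\A_{\Omega^\mu}).
\]
\end{theorem}

A $C^1$-small perturbation has small twist, and by interpolation the family $\Omega^\mu$ converges in every H\"older norm of exponent less than one. This gives the following.

\begin{corollary}\label{cor:C1}
Every Zoll odd-symplectic form $\Omega_0$ has a $C^1$-neighbourhood in $\Xi^2_{C_0}(\Sigma)$ on which
\begin{equation}\label{eq:sysdia}
P(\inf\A_\Omega)\leq\Vol(\Omega)\leq P(\sup\A_\Omega),
\end{equation}
with equality on either side exactly when $\Omega$ is Zoll. For $\vartheta<1$, it has no $C^{0,\vartheta}$-neighbourhood on which \eqref{eq:sysdia} holds.
\end{corollary}

Benedetti and Kang conjectured \eqref{eq:sysdia} on a $C^{k-1}$-neighbourhood of a Zoll form, with $k\geq2$ \cite[Conjecture 1]{BK}. They proved it on a $C^2$-neighbourhood in dimension three and when the real Euler class vanishes. Sanjay \cite{San} treated the remaining case $C_0^{n-1}=0$, again in the $C^2$-topology. Corollary \ref{cor:C1} is the strongest case $k=2$ of the conjecture.

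For contact forms $\alpha$, where $\Omega=d\alpha$, the inequality was proved for $C^3$-small perturbations of $\alpha$ in \cite{ABHS} on $S^3$, in \cite{BK2} in dimension three, and in \cite{AB} in all dimensions. Besse contact forms in dimension three were treated in \cite{ALM}. Abbondandolo, Benedetti and Edtmair lowered the hypothesis on $\alpha$ to $C^2$-closeness to a Zoll form and showed that $C^1$-closeness is not enough \cite[Corollary 1 and Proposition 3]{ABE}. All of these positive results need the derivative of $R-R_0$ to be small. In Theorem \ref{thm:main} it may be large, and Theorem \ref{thm:sharp} locates the threshold between the two results of \cite{ABE}. To our knowledge, both theorems are new for contact forms as well.

We do not decide the endpoint $K=\pi$, and our $\delta$ depends on $L$.

\subsection{Main technical results}\label{sec:tech}
We first fix some conventions. We consider forms $\Omega$ satisfying \eqref{eq:hyp}, take $\delta$ as small as needed, and put $\epsilon=\delta^{1/4}$. The positive constants $C,c$, and those implicit in $O(\cdot)$ and $\asymp$, are independent of $\Omega$ and $\delta$. On $\R^{2m}=\mathbb C^m$ we use $\omega=\langle J\cdot,\cdot\rangle$, with $J=i$, and its primitive $\lambda=\frac12\omega(z,dz)$.

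A \emph{tube} is an equivariant finite covering from $S^1\times B^9$ onto an open subset of $\Sigma$ which pulls $\Omega_0$ back to $\omega$, and $g$ to a metric equal to $dt^2+|dz|^2$ along $z=0$. Here $B^i\subset\R^{2m}$ is the open ball of radius $ir$ about the origin, and $r>0$ depends on the tube. By the slice theorem and the equivariant Darboux theorem, every orbit is the core of a tube, which has degree one if the orbit is free. We lift objects to tubes without changing their names.

In a tube write $hR=\partial_t+X$ with $X$ tangent to the balls. Then $h-1$ and $X$ are $O(\delta)$ and bounded in $C^1$. Since $\ker\alpha_0$ is tangent to the balls along $z=0$,
\begin{equation}\label{eq:twist}
\omega(D_zX\,w,w)=\tau_\Omega(\tilde w)+O(|z|+\delta)\qquad\text{for }|w|=1,
\end{equation}
where $\tilde w$ is the normalized lift of $w$ to $\ker\alpha_0$.

In Lemma \ref{lem:return} we define two functions on $\Sigma$. The number $v(x)$ is the distance by which the characteristic through $x$ fails to close after one turn. The number $F(x)$ is the action of the loop obtained by closing it up.

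\subsubsection{Normal form theorem}
The next theorem writes $\Omega$, in each tube, as the suspension of a non-negative Hamiltonian. It is proved in Section \ref{sec:nf}.

\begin{theorem}\label{thm:nf}
Given $K<\pi$ and $L$, there are finitely many tubes, whose subsets $S^1\times B^1$ cover $\Sigma$, with the following property for small $\delta$. If $\Omega$ satisfies \eqref{eq:hyp} and $\tau_\Omega\leq K$, then $a=\inf\A_\Omega$ is attained. In each tube there are a function $\sigma\geq0$ on $S^1\times B^2$ and a $C$-bi-Lipschitz embedding $u:S^1\times B^2\to S^1\times B^3$, preserving $t$ and $O(\epsilon)$-close to the inclusion, such that
\[
u^*\Omega=\omega+d(\sigma\,dt).
\]
Moreover, with $\varrho(z)=\big(\int_0^1\sigma(t,z)\,dt\big)^{1/2}$ and $\ell=(|F-a|+v^2)^{1/2}$:
\begin{enumerate}
\item $\A_\Omega(u(\cdot,z))=a+\varrho(z)^2$;
\item $\sigma=O(\varrho^2)$, $d_z\sigma=O(\varrho)$ and $\partial_tu=(hR)\circ u+O(\varrho)$;
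\item $\ell(u(t,z))\leq C\varrho(z)$ for all $t$, and $\varrho(z)\leq C\ell(u(0,z))$.
\end{enumerate}
\end{theorem}

The normal forms of \cite{AB,San} rest on the implicit function theorem, which is not available here. We instead cut the return map into short steps and, after each step, replace its generating function by a semiconvex envelope. This is modelled on Lasry--Lions regularization \cite{LL}, on Bernard's $C^{1,1}$ subsolutions of the Hamilton--Jacobi equation \cite{Ber}, and on their geometric interpretation by Arnaud \cite{Arn}. Generating functions were used to compare volume and action in \cite{ABHS}, and generating a return map by a Hamiltonian of one sign is an idea of \cite{Edt}.

\subsubsection{A formula for the volume}
The local normal forms need not agree on overlaps. The following formula, proved in Section \ref{sec:vol}, shows that this costs only a small relative error.

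\begin{theorem}\label{thm:vol}
In the setting of Theorem \ref{thm:nf}, index the tubes by $j$ and let $k_j$ be their degrees. Fix an invariant partition of unity $\{\chi_j\}$ subordinate to the images of $S^1\times B^1$. Then
\[
\Vol(\Omega)-P(a)=\sum_j\frac1{k_j}\int_{B^2}\big(\chi_j+O(\epsilon)\big)\,\varrho_j^2\;\omega^m .
\]
\end{theorem}

\subsection{Preliminaries}\label{sec:prelim}
The definitions below are those of \cite{BK}, written so as to include the Besse case. Let $\Omega=\Omega_0+d\beta$.

\subsubsection{The action}
If a loop $\gamma$ is uniformly close to a loop $\gamma_0(t)=\theta_t(x)$, we choose a thin cylinder $\Gamma$ with $\partial\Gamma=\gamma-\gamma_0$ and set
\[
\A_\Omega(\gamma)=\int_\gamma\beta+\int_\Gamma\Omega_0 .
\]
The first variation of $\A_\Omega$ in the direction $w$ is $\int_0^1\Omega(w,\dot\gamma)\,dt$. Fix a small $\epsilon_0>0$, depending only on the circle action. A \emph{short closed characteristic} is a loop $t\mapsto\varphi_{tT}(x)$ with $\varphi_T(x)=x$ and $|T-1|\leq\epsilon_0$. When $\Omega_0$ is Zoll, these are the closed characteristics considered in \cite{BK,San}.

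\subsubsection{The volume and the Zoll polynomial}
With $\Omega_s=\Omega_0+s\,d\alpha_0$, put
\[
\Vol(\Omega)=\int_0^1\!\!\int_\Sigma\beta\wedge(\Omega_0+s\,d\beta)^m\,ds,\qquad
P(A)=\int_0^A\!\!\int_\Sigma\alpha_0\wedge\Omega_s^m\,ds .
\]
Our statements do not depend on the choice of $\beta$. Indeed, adding an exact form to $\beta$ changes nothing. If we add an invariant closed form $\xi$, then $c_\xi=\xi(R_0)$ is constant, all actions change by $c_\xi$, and the volume changes by $c_\xi P'(0)$. Moreover $c_\xi P'(s)=\int_\Sigma\xi\wedge\Omega_s^m$ is independent of $s$, so $P$ is linear unless $c_\xi=0$. In the proofs we take the coexact primitive. Schauder estimates and interpolation then give
\begin{equation}\label{eq:beta}
\|\beta\|_{C^1}\leq C\|\Omega-\Omega_0\|_{C^{0,1/2}}=O(\epsilon^2).
\end{equation}

\subsection{Applications}
For a smooth convex body $D\subset\mathbb C^n$, let $\sys(D)$ be the least action of a closed characteristic on $\partial D$. Viterbo \cite{Vit} conjectured the inequality
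\begin{equation}\label{eq:vit}
\sys(D)^n\leq n!\,\vol(D),
\end{equation}
which is an equality for balls. It holds $C^2$-near the ball \cite{ABE} and for bodies in $\mathbb C^2$ invariant under the quaternion group \cite{CT}. Haim-Kislev and Ostrover \cite{HO} showed that it is false in general. We prove the following in Section \ref{sec:convex}.

\begin{theorem}\label{thm:convex}
Let $n\geq2$, and let $\mathcal K(k_0,k_1)$ be the set of smooth convex bodies in $\mathbb C^n$ whose principal curvatures lie in $[k_0,k_1]$, with the Hausdorff topology. Let $0<k_0\leq1\leq k_1<\infty$.
\begin{enumerate}
\item[(i)] If $k_0>\frac12$, then \eqref{eq:vit} holds on a neighbourhood of the unit ball in $\mathcal K(k_0,k_1)$.
\item[(ii)] For centrally symmetric bodies, the same is true for every $k_0>0$.
\item[(iii)] If $k_0<\frac12$ and $k_1$ is large enough, then \eqref{eq:vit} fails for bodies in $\mathcal K(k_0,k_1)$ arbitrarily close to the unit ball.
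\end{enumerate}
\end{theorem}

Matijevi\'c \cite{Mat} asked whether generalized Zoll convex bodies are local maximizers of the systolic ratio in the Hausdorff topology, in general or among centrally symmetric bodies. By (iii), the answer in general is no, even for the ball.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Suppose that $\tau_\Omega\leq K$, and apply Theorems \ref{thm:nf} and \ref{thm:vol}. By Lemma \ref{lem:return}, $|d(\ell^2)|\leq Cv\leq C\ell$ almost everywhere, so $\ell$ is $C$-Lipschitz. The same lemma gives $\ell\circ\varphi_s\asymp\ell$ for $|s|\leq2$. Hence
\[
\ell\big(\varphi_s(u_j(0,z))\big)\asymp\varrho_j(z),\qquad 0\leq s\leq2 .
\]
The maps $(s,z)\mapsto\varphi_s(u_j(0,z))$ have bounded multiplicity, and their Jacobians are bounded above and below. If there are $M$ tubes, the images of the sets $[0,2]\times\{\chi_j\geq\frac1{2M}\}$ contain the sets $\{\chi_j\geq\frac1M\}$, and so cover $\Sigma$. Therefore
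\[
\sum_j\int_{B^2}\chi_j\varrho_j^2\,\omega^m\asymp\sum_j\int_{B^2}\varrho_j^2\,\omega^m\asymp\int_\Sigma\ell^2\,\alpha_0\wedge\Omega_0^m .
\]
For small $\epsilon$, Theorem \ref{thm:vol} now yields
\begin{equation}\label{eq:deficit}
\Vol(\Omega)-P(\inf\A_\Omega)\asymp\int_\Sigma\ell^2\,\alpha_0\wedge\Omega_0^m .
\end{equation}
On a short closed characteristic of action $a+\Delta$ we have $\ell=\sqrt\Delta$. Thus $\ell\geq\frac12\sqrt\Delta$ on its $c\sqrt\Delta$-neighbourhood, which has volume at least $c\Delta^m$. The integral in \eqref{eq:deficit} is therefore at least $c\Delta^n$, which proves (i).

By \eqref{eq:deficit}, the left-hand side in (i) vanishes exactly when $\ell\equiv0$. Since $dF=O(v)$ and $F$ takes the value $a$, this is equivalent to $v\equiv0$, that is, to every point lying on a short closed characteristic.

Now let $\Omega_0$ be Zoll. Since $R=R_0+O(\delta)$, every period of $R$ in $(0,\frac74]$ is $1+O(\delta)$. If $v\equiv0$, the return time $T$ of Lemma \ref{lem:return} is constant on characteristics, and $TR$ generates a free circle action. Conversely, if $\Omega$ is Zoll, the minimal period of $R$ is a continuous function on $\Sigma$. It is $1+O(\delta)$ somewhere, hence everywhere, and so $v\equiv0$.

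Finally, replace $(\Omega_0,\beta,J_0)$ by $(-\Omega_0,-\beta,-J_0)$, with the corresponding orientation. The twist, the action and the volume change sign, and $P(A)$ becomes $-P(-A)$. So (ii) and its equality case follow from (i). \qed

\section{Examples violating the systolic inequality}\label{sec:examples}
We use the convention $\iota_{X_H}\omega=dH$. The action of a $1$-periodic orbit is the integral of $\lambda+H\,dt$ along it.

\begin{proposition}\label{prop:H}
For every $K>\pi$ there is $H\in C_c^\infty(S^1\times\R^{2m})$ with $D^2_zH<K$ and $\int H\,dt\wedge\omega^m<0$, all of whose $1$-periodic orbits have non-negative action.
\end{proposition}

Without the Hessian bound, Hamiltonians of this kind go back to \cite{ABHS}, and shrinking them to get counterexamples is the method of \cite{ABE}. The bound requires a different construction.

\begin{proof}
The function $\Theta(s)=2\pi-3\arccos\frac{s-1}2$ is increasing on $[0,3]$, with $\Theta(0)=0$ and $\Theta(2)=\pi$. Fix $b\in(2,3)$ with $\Theta(b)<K$.

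\step{Step 1: Three periodic shears.}
Let $\mathsf R_\vartheta$ be the clockwise rotation of the first complex coordinate by $\vartheta$, which is the flow of $\frac12|z_1|^2$. In that coordinate plane choose vectors $\mathsf e_1,\mathsf e_2,\mathsf e_3$ with $\mathsf e_{k+1}=\mathsf R_{2\pi/3}\mathsf e_k$ and $\omega(\mathsf e_k,\mathsf e_{k+1})=-1$, indices being taken modulo $3$. The linear forms $\xi_k=\omega(\mathsf e_k,\cdot)$ sum to zero. Let $h_k\geq0$ be a smooth function on $S^1$ of integral one supported in $(\frac{k-1}3,\frac k3)$. For a smooth $1$-periodic function $f$ and a constant $c_0$ put
\[
H^0_t(z)=\sum_{k=1}^3h_k(t)\,f\big(\xi_k(z)+\tfrac16\big)-c_0 .
\]
During the $k$-th third of the period, $\xi_k+\frac16$ keeps a constant value $s_k$ along an orbit, and the orbit moves by $f'(s_k)\mathsf e_k$. It closes up exactly when the three slopes $f'(s_k)$ have a common value $w$. In that case, if $z$ is the initial point,
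\[
s_1=\xi_1(z)+\tfrac16,\qquad s_2=\xi_2(z)+w+\tfrac16,\qquad s_3=\xi_3(z)+\tfrac16,
\]
and the orbit bounds a triangle of symplectic area $-w^2/2$. Thus $w=s_1+s_2+s_3-\frac12$, the point $s$ is critical for
\[
\Phi_f(s)=f(s_1)+f(s_2)+f(s_3)-\tfrac12\big(s_1+s_2+s_3-\tfrac12\big)^2,
\]
and the action of the orbit is $\Phi_f(s)-c_0$.

We claim that $f$ can be chosen so that $f''\leq b$ and all critical values of $\Phi_f$ exceed $3\int_0^1f$. We first allow $f$ to have concave corners, and call $s$ critical if $w=s_1+s_2+s_3-\frac12$ lies in $[f'(s_k+),f'(s_k-)]$ for each $k$. Modulo integer translations with zero sum, critical points stay in a fixed compact set. Under uniform convergence of functions with $f''\leq b$, limits of critical points are critical.

For small $\eta\geq0$ let $f_\eta$ be the periodic function equal to $\frac b2s^2-\eta|s|$ on $[-\frac12,\frac12]$. Its corners are concave, and $3\int_0^1f_\eta=\frac b8-\frac34\eta$. Consider a critical point for $f_0$, and let $j$ be the number of its coordinates in $\frac12+\Z$. The other coordinates lie in $w/b+\Z$. Hence
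\[
|w|\leq\frac b2,\qquad \Big(\frac{3-j}b-1\Big)w+\frac{j-1}2\in\Z,\qquad
\Phi_{f_0}(s)=\frac{jb}8+\Big(\frac{3-j}b-1\Big)\frac{w^2}2 .
\]
Since $2<b<3$, the possibilities are as follows.
\begin{itemize}
\item The case $j=0$ does not occur, because $(\frac3b-1)\frac b2<\frac12$.
\item If $j=1$, then $w=0$ and the value is $\frac b8$. Up to translations and permutations, $s=(\frac12,0,0)$.
\item If $j=2$, then $|w|=\frac b{2(b-1)}$ and the value is $\frac b4-\frac b{8(b-1)}>\frac b8$.
\item If $j=3$, then $|w|\leq1$ and the value is at least $\frac{3b}8-\frac12>\frac b8$.
\end{itemize}
For small $\eta>0$ it is therefore enough to examine the critical points of $\Phi_{f_\eta}$ near $(\frac12,0,0)$. There $w$ is small, which forces $s_1=\frac12$, and
\[
\Phi_{f_\eta}(s)\geq\frac b8-\frac\eta2+\sum_{k=2,3}\Big(\frac{b-2}2s_k^2-\eta|s_k|\Big)\geq\frac b8-\frac\eta2-\frac{\eta^2}{b-2}>\frac b8-\frac{3\eta}4 .
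\]
A sufficiently fine mollification $f$ of $f_\eta$ proves the claim.

Choose $c_0$ strictly between $3\int_0^1f$ and the least critical value. Then $H^0$ is periodic in space and has negative mean, and all its $1$-periodic orbits in $\R^{2m}$ have positive action. Also $D^2H^0_t\leq b\,D^2M_t$, where $M_t=\frac12\sum_kh_k(t)\xi_k^2$.

\step{Step 2: Compact support.}
Let $\chi,\tilde\chi:\R\to[0,1]$ be smooth, with $\chi=1$ on $(-\infty,0]$, $\chi=0$ on $[1,\infty)$, and $\tilde\chi$ compactly supported and equal to $1$ on $[-1,2]$. For a constant $A>0$ and large $N$ put
\[
H^1=\chi(y)H^0+A\tilde\chi(y),\qquad y=(|z|-N^2)/N .
\]
The first two derivatives of the cut-offs are $O(1/N)$. Hence $D^2H^1_t\leq b\,D^2M_t+O(1/N)$, and all orbits have speed at most $\|\nabla H^0\|_{C^0}+1$.

A $1$-periodic orbit meeting $\{0\leq y\leq1\}$ stays in $\{\tilde\chi=1\}$. Its action is positive if $A$ exceeds a constant depending only on $H^0$, and we fix such an $A$. In $\{y>1\}$ the Hamiltonian is autonomous, non-negative and has small Hessian, so the $1$-periodic orbits there are constant and have non-negative action. Orbits in $\{y<0\}$ have positive action for large $N$, since otherwise their translates would accumulate on an orbit of $H^0$ with non-positive action. Finally, the integral of $H^1$ is $-cN^{4m}+O(N^{4m-1})<0$.

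\step{Step 3: Evening out the Hessian bound.}
For $s\in[0,b]$ let $U^s_t$ be the linear flow of $sM_t$. By the threefold symmetry,
\[
U^s_1=V_s^3,\qquad V_s\,z=\mathsf R_{-2\pi/3}\big(z+s\,\xi_1(z)\mathsf e_1\big).
\]
On the first coordinate plane, $V_s$ has trace $-1+s\,\omega(\mathsf e_1,\mathsf e_3)=s-1$. So there is a smooth family of symplectic matrices $C_s$, with $C_0=I$, conjugating $V_s$ to $\mathsf R_{-\arccos((s-1)/2)}$. It follows that $U^s_1=C_s^{-1}\mathsf R_{\Theta(s)}C_s$. Hence
\[
\Psi^s_t=\mathsf R_{t\Theta(s)}\,C_s\,(U^s_t)^{-1}
\]
is $1$-periodic in $t$, and $\Psi^0_t=I$. The loop $t\mapsto\Psi^s_t$ is generated by
\[
Q^s_t=\tfrac12\Theta(s)|z_1|^2-sM_t\circ(\Psi_t^s)^{-1},\qquad D^2Q^s_t\leq\Theta(b).
\]

We cut this loop off slowly. Let $Z^s_t$ be the quadratic form generating $s\mapsto\Psi^s_t$, and let $\varsigma(z)=b\chi(\nu\log|z|)$ with $\nu>0$ small. Let $\psi_t$ be the time-one map of the Hamiltonian $\varsigma(z)Z_t^{s\varsigma(z)}(z)$, with time variable $s\in[0,1]$. Then $\psi_t$ is a loop of compactly supported symplectomorphisms, equal to $\Psi^b_t$ near the origin. Let $\tilde Q_t$ be its compactly supported Hamiltonian. Given $z_0\neq0$, conjugation by the dilation of ratio $|z_0|$ replaces $\varsigma$ by a function equal to $\varsigma(z_0)+O(\nu)$ in $C^\infty$ on compact subsets of $\R^{2m}\setminus\{0\}$, uniformly in $z_0$. Since dilations do not affect the derivative of a vector field,
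\[
D^2\tilde Q_t(z_0)=D^2Q_t^{\varsigma(z_0)}+O(\nu)<K .
\]

Replace $H^1$ by $\mu^2H^1(t,z/\mu)$, with $\mu$ so small that $\psi_t=\Psi^b_t$ near its support, and set $H_t=\tilde Q_t+H^1_t\circ\psi_t^{-1}$. On the support of the second summand, $D^2H_t\leq\Theta(b)+O(1/N)$. So $D^2H_t<K$ everywhere if $N$ was chosen large.

The map $\psi(t,z)=(t,\psi_t(z))$ pulls $\omega+d\tilde Q\wedge dt$ back to $\omega$. Since $H^1_c(S^1\times\R^{2m};\R)=0$, we have $\psi^*(\lambda+\tilde Q\,dt)=\lambda+dU$ with $U$ compactly supported. Consequently $\psi^*(\lambda+H\,dt)=\lambda+H^1dt+dU$, so the orbits of $H$ and $H^1$ have the same actions. By Stokes' theorem,
\[
n\int\tilde Q\,dt\wedge\omega^m=\int(\lambda+\tilde Q\,dt)\wedge(\omega+d\tilde Q\wedge dt)^m=\int dU\wedge\omega^m=0 .
\]
Hence $H$ and $H^1$ have the same integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take a tube around a free orbit, and put
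\[
H^\mu(t,z)=\mu^2H(t,z/\mu),\qquad \Omega^\mu=\Omega_0+d(H^\mu dt).
\]
Then $\Omega^\mu-\Omega_0$ is $O(\mu)$ and bounded in $C^1$. In the tube $X=X_{H^\mu}$, so $\omega(D_zX\,w,w)=D_z^2H^\mu(w,w)$, and \eqref{eq:twist} gives $\tau_{\Omega^\mu}\leq K$ for small $\mu$. Use the primitive $H^\mu dt$. The short closed characteristics in the tube are the $1$-periodic orbits of $H^\mu$, and all others have action zero. Thus $P(\inf\A_{\Omega^\mu})=P(0)=0$, whereas $\Vol(\Omega^\mu)=\int H^\mu dt\wedge\omega^m<0$.
\end{proof}

\section{Proof of the normal form theorem}\label{sec:nf}
After increasing $K$ within $(0,\pi)$, every orbit is the core of a tube so thin that the left-hand side of \eqref{eq:twist} is at most $K$ for small $\delta$. Fix finitely many such tubes whose subsets $S^1\times B^1$ cover $\Sigma$, and work in one of them. For the moment we define
\begin{equation}\label{eq:a}
a=\min_\Sigma\,(F+C_*v^2)=O(\epsilon^2),
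\end{equation}
where $C_*$ is a large constant. It will be chosen in Step 4, where we show that $a=\inf\A_\Omega$.

\step{Step 1: Cutting the return map into short steps.}
Identify a pair $(z,z')\in\R^{2m}\times\R^{2m}$ with $(x,p)$ by
\[
z=x+\tfrac12Jp,\qquad z'=x-\tfrac12Jp .
\]
Then
\begin{equation}\label{eq:poincare}
(z')^*\lambda-z^*\lambda=\langle p,dx\rangle+\tfrac12\,d\big(\omega(z,z')\big).
\end{equation}
A function $G$ \emph{generates} a map $z\mapsto z'$ if the graph of the map is $\{p=\nabla G(x)\}$.

Let $N$ be a large integer and assume $\epsilon\leq N^{-2}$. Until $N$ is fixed in Step 3, all constants are independent of $N$. Apply Moser's argument on the slice $\{t=k/N\}$ to the forms $\omega+s\,d\beta$. By \eqref{eq:hyp} and \eqref{eq:beta}, the Moser vector field is $O(\epsilon)$ in $C^1$. We get embeddings $e_k$ of $B^8$ into these slices, $O(\epsilon)$-close to the inclusions in $C^1$, with $e_k^*\Omega=\omega$ and $e_N=e_0$. Adding to $\lambda+\beta-a\,dt$ the differential of a function of size $O(\epsilon)$, we obtain a primitive $\Lambda$ of $\Omega$ with $e_k^*\Lambda=\lambda$ for all $k$. On loops near the fibres,
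\begin{equation}\label{eq:Lambda}
\int_\gamma\Lambda=\A_\Omega(\gamma)-a .
\end{equation}

The characteristic starting at $e_{k-1}(z)$ reaches the next slice at a point $e_k(f_k(z))$. Let $W_k(z)$ be the integral of $\Lambda$ along this arc, so that $f_k^*\lambda-\lambda=dW_k$. We have $f_k(z)=z+O(\epsilon)$ and $Df_k=I+\mathsf M/N+O(N^{-2})$, where $\mathsf M$ is the average of $D_zX$ along the arc. By \eqref{eq:poincare}, $f_k$ is generated by the function $S_k$ defined by
\begin{equation}\label{eq:W}
W_k(z)=S_k\Big(\frac{z+f_k(z)}2\Big)+\tfrac12\,\omega(z,f_k(z)).
\end{equation}
This function is $O(\epsilon)$ in $C^1$, and $D^2S_k=J\mathsf M/N+O(N^{-2})$. Therefore
\begin{equation}\label{eq:Sk}
-\frac CN\leq D^2S_k\leq\frac KN+\frac C{N^2}.
\end{equation}
Multiply $S_k$ by a fixed cut-off with values in $[0,1]$, equal to $1$ on $B^6$ and supported in $B^7$. This preserves \eqref{eq:Sk}. From now on $f_k$ is the compactly supported symplectomorphism of $\R^{2m}$ generated by the new $S_k$, and $W_k$ is given by \eqref{eq:W}. Put $\phi_k=f_k\circ\dots\circ f_1$. Orbits starting in $B^5$ are not affected by the cut-off.

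\step{Step 2: Transporting generating functions.}
We let $f_k$ act on $1$-jets $(x,p,y)$. The map $\hat f_k$ fixes $z$, replaces $z'$ by $f_k(z')$, and adds $W_k(z')$ to $y+\frac12\omega(z,z')$. By \eqref{eq:poincare} it preserves $dy-\langle p,dx\rangle$, and it commutes with translations in $y$. Put
\[
\eta=\frac{\pi-K}6,\qquad K'=K+\eta,\qquad \kappa(\vartheta)=2\tan\frac\vartheta2,
\]
and note that $\kappa'=1+\kappa^2/4$. By a \emph{paraboloid} we mean a quadratic polynomial whose Hessian is a non-zero multiple of the identity.

\begin{lemma}\label{lem:step}
Let $N$ be large, let $|\vartheta|\leq\pi-\eta$, and let $G$ be a $C^{1,1}$ function on $\R^{2m}$ with $|D^2G|\leq\kappa(\pi-\eta)$. Then $\hat f_k^{\pm1}$ maps the jets of $G$ onto the jets of a $C^{1,1}$ function $\F_k^{\pm1}G$, and:
\begin{enumerate}
\item[(a)] if $D^2G\leq\kappa(\vartheta)$, then $D^2\F_kG\leq\kappa(\vartheta+K'/N)$;
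\item[(b)] if $D^2G\geq\kappa(\vartheta)$, then $D^2\F_k^{-1}G\geq\kappa(\vartheta-K'/N)$ and $D^2\F_kG\geq\kappa(\vartheta)-C/N$;
\item[(c)] if $G$ has compact support and $Q$ is a paraboloid with Hessian $\kappa(\vartheta)$, then $\F_k^{\pm1}$ preserves each of the inequalities $G\leq Q$ and $G\geq Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of the jet of $G$ at $x$ has base point $x+\frac12(f_k(z')-z')$ and slope $\nabla G(x)+J(f_k(z')-z')$, where $z'=x-\frac12J\nabla G(x)$. The base point differs from $x$ by an $O(1/N)$-Lipschitz map, so $\F_kG$ is well defined. Write $\mathsf A=D^2G(x)$, $E=I-\frac12J\mathsf A$ and $\mathsf S=D^2S_k$. Since $J(Df_k-I)=\mathsf S+O(N^{-2})$, almost everywhere and at corresponding points we have
\[
D^2\F_kG=(\mathsf A+\mathsf SE)\big(I-\tfrac12J\mathsf SE\big)^{-1}+O(N^{-2})=\mathsf A+E^T\mathsf SE+O(N^{-2}).
\]
Suppose $\mathsf A=\kappa(\vartheta)-\mathsf D$ with $\mathsf D\geq0$. For a unit vector $w$ put $d=\langle\mathsf Dw,w\rangle$. Then $|\mathsf Dw|\leq C\sqrt d$, so $|Ew|^2\leq\kappa'(\vartheta)+C\sqrt d$. By \eqref{eq:Sk},
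\[
D^2\F_kG(w,w)\leq\kappa(\vartheta)-d+\frac KN\big(\kappa'(\vartheta)+C\sqrt d\big)+\frac C{N^2}\leq\kappa(\vartheta)+\frac KN\kappa'(\vartheta)+\frac{C'}{N^2}.
\]
This proves (a). For $\F_k^{-1}$ the same formula holds with $-\mathsf S$ in place of $\mathsf S$, which gives the first half of (b). The second half follows from $\mathsf S=O(1/N)$.

For (c), note that $\F_k^{\pm1}Q-\F_k^{\pm1}G$ and $Q-G$ agree outside a compact set. They also have the same critical values, because a critical value is the difference of the $y$-coordinates of two jets with equal $(x,p)$. So they have the same minimum if $\vartheta>0$ and the same maximum if $\vartheta<0$.
\end{proof}

\step{Step 3: Envelopes.}
With $\vartheta_k=K'k/N$, define numbers $b'_k<b_k<\kappa_k^-<0<\kappa_k^+$ by
\begin{gather*}
\kappa^+_k=\kappa(\vartheta_k+\eta),\qquad \kappa_k^-=\kappa(\vartheta_k-K'-\eta),\\
b_k=\kappa(\vartheta_k-K'-2\eta),\qquad b_k'=\kappa(\vartheta_k-K'-3\eta).
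\end{gather*}
Start from $G_0=0$. For $1\leq k\leq N$ put $\tilde G_k=\F_kG_{k-1}$, and define $G_k\leq\tilde G_k$ by requiring that $G_k-\frac{b_k}2|x|^2$ be the convex envelope of $\tilde G_k-\frac{b_k}2|x|^2$.

These functions have compact support. Indeed, if $\tilde G_k$ does, then $\frac{b_k}2|x-x_0|^2$ touches it from below at every sufficiently distant point $x_0$. By Carath\'eodory's theorem and superlinearity, every $x$ is a convex combination $\sum c_ix^i$, with $c_i>0$, such that
\begin{equation}\label{eq:env}
G_k(x)=\sum_ic_i\Big(\tilde G_k(x^i)-\frac{b_k}2|x^i-x|^2\Big),
\end{equation}
and $G_k(x)$ is the minimum of all such expressions. Translating all the $x^i$ by the same vector shows that $G_k$ inherits the upper Hessian bound of $\tilde G_k$. Hence, for $N$ large, Lemma \ref{lem:step} and induction give
\begin{equation}\label{eq:hess}
b_k\leq D^2G_k\leq\kappa_k^+,\qquad b_k'\leq D^2\tilde G_k\leq\kappa_k^+ .
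\end{equation}
We now fix $N$. Let $Q_k^\pm[j]$ be the paraboloid with Hessian $\kappa_k^\pm$ that has $j$ as one of its jets. By Lemma \ref{lem:step}, for every jet $j$ and every constant $d$,
\begin{align}
G_{k-1}\leq Q^+_{k-1}[j]\quad&\Longrightarrow\quad\tilde G_k\leq Q_k^+[\hat f_kj],\label{eq:fwd}\\
\tilde G_k\geq Q_k^-[\hat f_kj]-d\quad&\Longrightarrow\quad G_{k-1}\geq Q^-_{k-1}[j]-d.\label{eq:bwd}
\end{align}

\step{Step 4: The last envelope is non-negative.}
For $z\in\R^{2m}$ put
\[
j_k(z)=(x_k,p_k,y_k)=\hat f_k\circ\dots\circ\hat f_1(z,0,0).
\]
Then $x_k-z$, $p_k$ and $y_k$ are $O(\epsilon)$. Let $z\in B^5$. We have $|p_N|=|\phi_N(z)-z|$, and $y_N$ is the integral of $\Lambda$ over one turn of the characteristic through $e_0(z)$, closed up by the image under $e_0$ of a straight segment. By transversality of the slice, \eqref{eq:Lambda} and Lemma \ref{lem:return}(b),
\begin{equation}\label{eq:yN}
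|p_N|\asymp v(e_0(z)),\qquad y_N=F(e_0(z))-a+O(|p_N|^2),
\end{equation}
with constants independent of $C_*$. So \eqref{eq:a} gives a constant $C_*'$ with
\begin{equation}\label{eq:weak}
y_N\geq-C_*'|p_N|^2\qquad\text{for }z\in B^5 .
\end{equation}

\emph{Claim: if $j$ is a jet of $G_N$ and $G_N\geq Q_N^-[j]$, then $j=j_N(z)$ for some $z$.}

Suppose that $j$ is the jet of $G_k$ at $x$ and that $G_k\geq Q_k^-[j]$. Then \eqref{eq:env} gives
\[
G_k(x)\geq G_k(x)+\frac{\kappa_k^--b_k}2\sum_ic_i|x^i-x|^2 .
\]
So all $x^i$ equal $x$, and $\tilde G_k(x)=G_k(x)$. As $\tilde G_k\geq G_k$, it follows that $j$ is a jet of $\tilde G_k$. Hence $\hat f_k^{-1}j$ is a jet of $G_{k-1}$, and $G_{k-1}\geq Q^-_{k-1}[\hat f_k^{-1}j]$ by \eqref{eq:bwd}. Descending to $G_0=0$ proves the claim.

Apply the claim at a minimum point of $G_N$. It shows that $\mu=-\min G_N\geq0$ is $O(\epsilon)$. Let $\chi$ be a fixed smooth function with $\chi=0$ on $B^3$ and $\chi=1$ outside $B^4$. If $G_N$ were negative somewhere in $B^3$, then $G_N+\mu\chi^2$ would have a negative minimum at some $x\in B^4$. Since $D^2(\mu\chi^2)\leq|\kappa_N^-|$, the claim applies to the jet of $G_N$ at $x$. This gives $z\in B^5$ with
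\[
y_N<-\mu\chi(x)^2,\qquad |p_N|^2\leq C\mu^2\chi(x)^2,
\]
which contradicts \eqref{eq:weak} for small $\epsilon$. Thus $G_N\geq0$ on $B^3$.

Now let $z\in B^2$. Iterating \eqref{eq:fwd} gives $G_k\leq\tilde G_k\leq Q_k^+[j_k(z)]$. In particular $y_N\geq G_N(x_N)\geq0$. Every point of $\Sigma$ has the form $\varphi_s(e_0(z))$ with $|s|\leq2$ and $z\in B^2$, in some tube. So \eqref{eq:yN} and Lemma \ref{lem:return}(c) give $F-a\geq-C_1v^2$ on $\Sigma$, with $C_1$ independent of $C_*$. Choose $C_*>C_1$. Then $v$ vanishes at every minimum point in \eqref{eq:a}, so $a$ is the least action of a short closed characteristic.

Put $d^2=y_N+|p_N|^2$, so that $d\leq C\ell(e_0(z))=O(\epsilon)$. Since $G_N\geq0$ on $B^3$ and $G_N\geq-\mu$ everywhere,
\[
Q_N^-[j_N(z)](x)\leq Cd^2+\frac{\kappa_N^-}4|x-x_N|^2\leq Cd^2+G_N(x)\qquad\text{for all }x .
\]
Iterating \eqref{eq:bwd}, we obtain for $1\leq k\leq N$
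\begin{equation}\label{eq:squeeze}
Q_k^-[j_k(z)]-Cd^2\leq G_k\leq\tilde G_k\leq Q_k^+[j_k(z)] .
\end{equation}

\step{Step 5: A monotone isotopy.}
Divide $[0,1]$ into $N+1$ equal intervals. On the $k$-th one, for $k\leq N$, let $G^t$ move affinely from $\tilde G_k$ to $G_k$. On the last one let it move affinely from $G_N$ to $0$, and use the index $k=N$ there. By \eqref{eq:hess}, $b_k'\leq D^2G^t\leq\kappa_k^+$.

The crucial consequence of $K<\pi$ is that $K'+4\eta<\pi$, and hence
\[
|b_k'|\,\kappa_k^+<4 .
\]
A symmetric matrix with $b'_k\leq\mathsf A\leq\kappa_k^+$ satisfies $\langle(\mathsf A-b_k')w,(\mathsf A-\kappa_k^+)w\rangle\leq0$. If $\mathsf Aw=\pm2Jw$, this reads $(4+b_k'\kappa_k^+)|w|^2\leq0$, so $w=0$. The matrices $I\pm\frac12J\mathsf A$ are therefore invertible, uniformly so by compactness. Apply this to averages of $D^2G^t$ along segments. It shows that the maps $x\mapsto x\pm\frac12J\nabla G^t(x)$, which are the identity outside a compact set, are uniformly bi-Lipschitz homeomorphisms.

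Thus $G^t$ generates a bi-Lipschitz map $\psi^t$. Set $\zeta_t=\phi_k^{-1}\circ\psi^t$. By the definition of $\F_k$, this is a continuous path from the identity to $\phi_N^{-1}$. For $z\in B^2$, let $x=x(t,z)$ solve $z=x+\frac12J\nabla G^t(x)$, and put
\[
\sigma(t,z)=-(\partial_tG^t)(x).
\]

We use Glaeser's elementary inequality: a non-negative function $G$ with bounded $C^{1,1}$-norm on a ball satisfies $|\nabla G|^2\leq CG$ on any fixed smaller concentric ball. By \eqref{eq:squeeze}, the non-negative functions $Q_k^+[j_k(z)]-G_k$ and $Q_k^+[j_k(z)]-\tilde G_k$ are $O(d^2)$ at $x_k$. Together with $|p_N|\leq d$ and $0\leq G_N(x_N)\leq d^2$, this gives, on all $N+1$ intervals,
\[
\nabla G^t(x_k)=p_k+O(d),\qquad \partial_tG^t(x_k)=O(d^2).
\]
Since $z=x_k+\frac12Jp_k$, it follows that $x=x_k+O(d)$. The function $-\partial_tG^t$ is non-negative on $B^3$, so Glaeser's inequality applies to it too. We conclude that
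\begin{equation}\label{eq:sigma}
0\leq\sigma\leq Cd^2,\qquad |d_z\sigma|+|\partial_t\zeta_t(z)|\leq C|\nabla\partial_tG^t(x)|\leq C\sqrt\sigma .
\end{equation}

\step{Step 6: The embedding.}
For $t\in[0,1]$, let $\mathcal E(t,z)$ be the point reached from $e_0(z)$ by following $\partial_t+X$ for time $t$, and let $I(t,z)$ be the integral of $\Lambda$ along the way. Then
\[
\mathcal E^*\Lambda=\lambda+dI,\qquad\phi_k^*\lambda=\lambda+dI(k/N,\cdot),\qquad \mathcal E(1,\cdot)=e_0\circ\phi_N .
\]
Define $u(t,z)=\mathcal E(t,\zeta_t(z))$. Since $u(1,\cdot)=e_0=u(0,\cdot)$, this is a bi-Lipschitz embedding of $S^1\times B^2$. It preserves $t$ and is $O(\epsilon)$-close to the inclusion.

On the graph of $\psi^t$ we have $\langle p,dx\rangle=d(G^t(x))+\sigma\,dt$. So \eqref{eq:poincare} gives $u^*\Lambda=\lambda+\sigma\,dt+dU$, where
\[
U=G^t(x)+\tfrac12\,\omega(z,\psi^t(z))+I(t,\zeta_t(z))-I(k/N,\zeta_t(z)).
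\]
By the definitions of $W_k$ and $\hat f_k$, the function $U$ is continuous at the division points and vanishes at $t=0$ and $t=1$. This proves the formula for $u^*\Omega$ and, by \eqref{eq:Lambda}, statement (1).

By \eqref{eq:sigma}, $|\partial_tu-hR|\leq C\sqrt\sigma$, and the integral of this in $t$ is at most $C\varrho$. Lemma \ref{lem:return}(b) and (1) give $\ell(u(t,z))\leq C\varrho(z)$. On the other hand $\sigma\leq Cd^2\leq C\ell(u(0,z))^2$. Statements (2) and (3) follow. \qed

\section{Proof of Theorem \ref{thm:vol}}\label{sec:vol}
We use the transgression form $\CS$, the embedding $\Sigma\subset\R^{D}$, the retraction $\Pi$, the return time $T$ and the loops $\gamma_x$ of the Appendix. In this section put $\psi_t(x)=\varphi_{tT(x)}(x)$.

\step{Step 1: An almost equivariant map.}
Define
\[
\bar q(x)=\int_0^1\theta_{-t}\psi_t(x)\,dt,\qquad q=\Pi\circ\bar q .
\]
Then $q=\mathrm{id}+O(\delta)$ and $dq=O(1)$. We do not need $q$ to be invertible. We have $d\psi_t(TR)=(1+t\,dT(R))\,\partial_t\psi_t$ and $dT(R)=O(v)$. Integration by parts gives $d\bar q(TR)=R_0(\bar q)+O(v)$, where $R_0$ also denotes the generator of the linear action on $\R^D$. As $\Pi$ is equivariant,
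\begin{equation}\label{eq:q}
dq(TR)=R_0\circ q+O(v).
\end{equation}
Let $q_s=\Pi((1-s)\,\mathrm{id}+s\bar q)$ and
\[
\beta_1=\beta-a\alpha_0-\int_0^1\Omega_a(\partial_sq_s,dq_s\,\cdot)\,ds .
\]
Then $\beta_1=O(\epsilon)$ and $\Omega=q^*\Omega_a+d\beta_1$. Apply Lemma \ref{lem:cs} with the second form fixed at $\Omega$, while the first moves along $\Omega_s$ from $\Omega_0$ to $\Omega_a$, and then along $q_s^*\Omega_a$. The first path contributes $-P(a)$. The second contributes nothing, because $\Omega_a^{m+1}=0$. So
\begin{equation}\label{eq:global}
\Vol(\Omega)-P(a)=\int_\Sigma\CS(q^*\Omega_a,\beta_1).
\end{equation}
Define the action of $\Omega_a$ using the primitive $a\alpha_0$. For loops near the fibres, the first variation formula gives
\begin{equation}\label{eq:periods}
\int_\gamma\beta_1=\A_\Omega(\gamma)-\A_{\Omega_a}(q\circ\gamma).
\end{equation}

\step{Step 2: A better primitive.}
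Let $I_t(x)$ be the integral of $\beta_1$ along $s\mapsto\psi_s(x)$, $0\leq s\leq t$, and put $\beta_2=\beta_1+d\int_0^1I_t\,dt$. Both \eqref{eq:global} and \eqref{eq:periods} remain true for $\beta_2$. By Cartan's formula,
\[
\psi_t^*\beta_1-\beta_1-dI_t=T\int_0^t\psi_s^*(\iota_Rd\beta_1)\,ds .
\]
The right-hand side vanishes on $R$. It is $O(v)$, because $\iota_Rd\beta_1=-\iota_Rq^*\Omega_a=O(v)$ by \eqref{eq:q}. Hence $\beta_2=O(\epsilon)$ and $\beta_2(TR)=I_1+O(\epsilon v)$.

Apply Stokes' theorem to the projected straight homotopy from the arc $t\mapsto\psi_t(x)$ to the loop $\gamma_x$. The remaining side has length $O(v)$ and the integral of $d\beta_1$ is $O(v^2)$. So $I_1(x)=\int_{\gamma_x}\beta_1+O(\epsilon v)$. By \eqref{eq:q} and Lemma \ref{lem:return}(b) for $\Omega_a$, we have $\A_{\Omega_a}(q\circ\gamma_x)=a+O(v^2)$. Thus \eqref{eq:periods} gives $I_1=F-a+O(\epsilon v)$. Since $\ell=O(\epsilon)$, we obtain
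\begin{equation}\label{eq:gauge}
\beta_2=O(\epsilon),\qquad\beta_2(R)=O(\epsilon\ell).
\end{equation}

\step{Step 3: Localization.}
Insert $1=\sum_j\chi_j\circ q$ in \eqref{eq:global}, with $\beta_2$ in place of $\beta_1$. Fix $j$ and work in the $j$-th tube. There $\chi_j$ depends only on $z$, and $\Omega_a$ is the pullback of a closed form $\omega_a$ on the ball. Let $w:S^1\times B^2\to\R^{2m}$ be the second component of $q\circ u$, and put $\chi=\chi_j\circ w$. Because $u$ is close to the inclusion, it preserves orientation, its image contains the support of $\chi_j\circ q$, and $\chi$ has compact support. The $j$-th term is therefore
\begin{equation}\label{eq:jterm}
\frac1{k_j}\int_{S^1\times B^2}\chi\,\CS(w^*\omega_a,u^*\beta_2).
\end{equation}

Given a function $\mu(z)\geq0$, say that a form $\xi$ has \emph{size} $\mu$ if $\xi=O(\mu)$ and $\iota_{\partial_t}\xi=O(\mu\varrho)$. Sizes multiply under wedge products, and a form of top degree and size $\mu$ is $O(\mu\varrho)$. By \eqref{eq:q} and Theorem \ref{thm:nf}, $w$ is $C$-Lipschitz and $\partial_tw=O(\varrho)$. Put
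\[
w_s=(1-s)\,w(0,\cdot)+s\,w,\qquad \nu^s=\omega_a(\partial_sw_s,dw_s\,\cdot).
\]
Theorem \ref{thm:nf} and \eqref{eq:gauge} show that:
\begin{itemize}
\item $d\chi$, $w_s^*\omega_a$ and $\omega+s\,d(\sigma\,dt)$ have size $1$;
\item $\nu^s$ and $\sigma\,dt$ have size $\varrho$;
\item $u^*\beta_2$ and the $t$-independent form $\bar\beta=u(0,\cdot)^*\beta_2$ have size $\epsilon$.
\end{itemize}
Define
\[
\alpha^s=\bar\beta+s\,\sigma\,dt-\int_0^s\nu^{s'}ds' .
\]
This form has size $\epsilon$, and $w_s^*\omega_a+d\alpha^s=\omega+s\,d(\sigma\,dt)$. In particular $u^*\beta_2-\alpha^1$ is closed. It vanishes on the slice $t=0$. Its integral over each circle $S^1\times\{z\}$ is zero, by \eqref{eq:periods} and Theorem \ref{thm:nf}(1). So it equals $df$ for a Lipschitz function $f$ vanishing at $t=0$, and integration in $t$ gives $f=O(\epsilon\varrho)$.

Replacing $u^*\beta_2$ by $\alpha^1$ in \eqref{eq:jterm} produces, after integration by parts, an error of the form $\int f\,d\chi\wedge\xi$, with $\xi$ of size $1$. Its integrand is $O(\epsilon\varrho^2)$.

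Next, $\CS(w_0^*\omega_a,\alpha^0)=0$, since it is a $(2m+1)$-form pulled back from $B^2$. Also $\nu^s\wedge w_s^*\omega_a^m=0$, since $\omega_a^{m+1}=0$. Lemma \ref{lem:cs} gives
\[
\int\chi\,\CS(w^*\omega_a,\alpha^1)=\int\chi\,\sigma\,dt\wedge\omega^m+\int_0^1\!\!\int d\chi\wedge Y^s\,ds ,
\]
where $Y^s$ has size $\epsilon\varrho$. The last integrand is again $O(\epsilon\varrho^2)$. Finally $\chi=\chi_j+O(\epsilon)$, $\sigma\geq0$ and $\int_0^1\sigma\,dt=\varrho^2$. Summing over $j$ proves the theorem. \qed

\section{Hamiltonian dynamics on convex hypersurfaces}\label{sec:convex}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Write $\lambda$ also for the standard primitive on $\mathbb C^n$. On $\Sigma=S^{2n-1}$ take $\Omega_0=d\lambda$, $\theta_t=e^{2\pi it}$, $\alpha_0=\lambda/\pi$ and $J_0=i$. Let $\rho:\Sigma\to(0,\infty)$ be the radial function of $D$. If convex bodies converge to the unit ball, then $\rho\to1$ in $C^1$. In terms of the round metric $g_S$, the second fundamental form of $\partial D$ is
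\begin{equation}\label{eq:II}
\frac{\rho^2g_S+2\,d\rho\otimes d\rho-\rho\operatorname{Hess}\rho}{\sqrt{\rho^2+|d\rho|^2}} .
\end{equation}
So, as $D$ tends to the ball in $\mathcal K(k_0,k_1)$, the Hessian of $\rho$ stays bounded and is at most $1-k_0+o(1)$.

The odd-symplectic form of $\partial D$ pulls back to $\Omega=\Omega_0+d(H\alpha_0)$, with $H=\pi(\rho^2-1)$. On $\ker\alpha_0$ we have $\iota_{R-R_0}(\Omega_0+H\,d\alpha_0)=dH$. Differentiating this identity gives
\[
\tau_\Omega(w)=\operatorname{Hess}H(w,w)+o(1)\leq2\pi(1-k_0)+o(1).
\]
If $k_0>\frac12$, Theorem \ref{thm:main}(i) applies. With the primitive $H\alpha_0$,
\[
n\Vol(\Omega)=n!\vol(D)-\pi^n,\qquad nP(A)=(\pi+A)^n-\pi^n,\qquad \A_\Omega(\gamma)=\int_\gamma\rho^2\lambda-\pi .
\]
This proves (i).

If $D=-D$, work on $\Sigma/\{\pm1\}$. There $\alpha_0=2\lambda/\pi$ and $H=\frac\pi2(\rho^2-1)$, so the twist is at most $\pi(1-k_0)+o(1)$. Theorem \ref{thm:main}(i) gives $(\pi+2\inf\A_\Omega)^n\leq n!\vol(D)$. The double of a short closed characteristic $\gamma$ lifts to a closed characteristic of $\partial D$ of action $\pi+2\A_\Omega(\gamma)$. This proves (ii).

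For (iii), choose $\pi<K<2\pi(1-k_0)$ and let $H^\mu$ be as in the proof of Theorem \ref{thm:sharp}. Near a Hopf circle use the coordinates
\[
(t,z,y)\longmapsto e^{2\pi it}\big(z,\sqrt{1+y/\pi-|z|^2}\big),
\]
in which the standard primitive is $\lambda+(\pi+y)\,dt$. Define $D_\mu$ by replacing the part $\{y\leq0\}$ of the ball in this chart by $\{y\leq H^\mu(t,z)\}$. Since $H^\mu$ has negative integral, $\vol(D_\mu)<\pi^n/n!$. The short closed characteristics have action at least $\pi$ by Proposition \ref{prop:H}. The others have action greater than $3\pi/2$ for small $\mu$, by the gap in the periods noted in Section \ref{sec:main}. So \eqref{eq:vit} fails.

The radial function of $D_\mu$ solves $\pi(\rho^2-1)=H^\mu(t,\rho z)$. Hence $\rho\to1$ in $C^1$, $D_z^2\rho=\frac1{2\pi}D_z^2H^\mu+o(1)$, and the remaining second derivatives are $o(1)$. By \eqref{eq:II}, the principal curvatures are bounded and at least $1-K/2\pi-o(1)>k_0$. In particular $D_\mu$ is convex.
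\end{proof}

\section{Appendix: Some facts about differential forms and almost closed orbits}

\subsection{Transgression}
The non-smooth forms in this paper are sums, or integrals over a parameter, of forms $h_0\,dh_1\wedge\dots\wedge dh_k$ with Lipschitz functions $h_i$. Pullback, the Leibniz rule and Stokes' theorem extend to them by mollification. For a closed $2$-form $\Theta_0$ and a $1$-form $\alpha$, put $\Theta_r=\Theta_0+r\,d\alpha$ and
\[
\CS(\Theta_0,\alpha)=\int_0^1\alpha\wedge\Theta_r^m\,dr .
\]

\begin{lemma}\label{lem:cs}
Suppose that $\Theta_0$ and $\alpha$ depend on $s$, with $\partial_s\Theta_0=d\nu_0$ and $\partial_s\alpha=\nu_1-\nu_0$. Put $\nu_r=(1-r)\nu_0+r\nu_1$. Then
\[
\partial_s\CS(\Theta_0,\alpha)=\nu_1\wedge\Theta_1^m-\nu_0\wedge\Theta_0^m-dY,\qquad Y=m\int_0^1\alpha\wedge\nu_r\wedge\Theta_r^{m-1}\,dr .
\]
\end{lemma}

\begin{proof}
Since $\partial_s\Theta_r=d\nu_r$, the Leibniz rule gives
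\[
\partial_s(\alpha\wedge\Theta_r^m)=\partial_r(\nu_r\wedge\Theta_r^m)-m\,d(\alpha\wedge\nu_r\wedge\Theta_r^{m-1}).
\]
Now integrate in $r$.
\end{proof}

\subsection{Almost closed orbits}
By the Mostow--Palais theorem, $\Sigma$ embeds in some $\R^D$ in such a way that $\theta_t$ is the restriction of an orthogonal linear action. The nearest-point retraction $\Pi$ onto $\Sigma$ is then equivariant. Assume \eqref{eq:hyp} and \eqref{eq:beta}. Then $R=R_0+O(\delta)$ is bounded in $C^1$, so $\varphi_t=\theta_t+O(\delta)$ and $d\varphi_t=O(1)$ for bounded $t$. The function $t\mapsto\langle\varphi_t(x)-x,R_0(x)\rangle$ has derivative at least $c$ on $[1-\epsilon_0,1+\epsilon_0]$, and it has a unique zero $T=T(x)$ there. Define
\begin{gather*}
v(x)=|\varphi_T(x)-x|,\qquad F(x)=\A_\Omega(\gamma_x),\\
\gamma_x(t)=\Pi\big(\varphi_{tT}(x)-t(\varphi_T(x)-x)\big),\quad 0\leq t\leq1 .
\end{gather*}
Then $v(x)=0$ exactly when $x$ lies on a short closed characteristic, and in that case $F(x)$ is its action.

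\begin{lemma}\label{lem:return}
The following hold for small $\delta$.
\begin{enumerate}
\item[(a)] The functions $T$ and $v$ are $C$-Lipschitz, $T=1+O(\delta)$, $v=O(\delta)$ and $F=O(\epsilon^2)$. Moreover $dT(R)=O(v)$ and $dF=O(v)$.
\item[(b)] Let $\gamma$ be a Lipschitz loop and $h(t)=1+O(\epsilon)$ a function such that
\[
d:=\int_0^1|\dot\gamma-hR(\gamma)|\,dt=O(\epsilon).
\]
Then $v(x)=O(d)$ and $F(x)=\A_\Omega(\gamma)+O(d^2)$ at every point $x$ of $\gamma$.
\item[(c)] For $|s|\leq2$ we have $v\circ\varphi_s\asymp v$ and $F\circ\varphi_s=F+O(v^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence of (a) follows from the implicit function theorem and \eqref{eq:beta}. Differentiating the equation for $T$ along $R$ gives
\[
\big\langle(1+dT(R))\,R(\varphi_T(x))-R(x),\,R_0(x)\big\rangle=O(v),
\]
so $dT(R)=O(v)$. Since $\dot\gamma_x=TR(\gamma_x)+O(v)$ and $\iota_R\Omega=0$, the first variation formula gives $dF=O(v)$.

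In (b), reparametrize $\gamma$ so that $\gamma(0)=x$ and $h$ is constant. This changes neither $d$ nor the action. Gronwall's inequality gives $\gamma(t)=\varphi_{th}(x)+O(d)$. Taking $t=1$, we get $h=T(x)+O(d)$ and $v(x)=O(d)$. The cylinder $\Gamma(s,t)=\Pi((1-s)\gamma_x(t)+s\gamma(t))$ then satisfies
\[
\partial_s\Gamma=O(d),\qquad\int_0^1|\partial_t\Gamma-T(x)R(\Gamma)|\,dt=O(d).
\]
Hence $\int_\Gamma\Omega=O(d^2)$.

For (c), note that $\varphi_s(x)$ lies within $O(v(x))$ of a point of $\gamma_x$. Apply (b) to $\gamma_x$ and then use (a). This gives the estimate for $F$ and the bound $v\circ\varphi_s\leq Cv$. Replacing $s$ by $-s$ gives the reverse bound.
\end{proof}

\end{document}
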